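\documentclass[11pt]{article}
\usepackage[a4paper,hmargin=26mm,vmargin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Poh}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\title{Isolated singularities of the $k$-Hessian Lane--Emden equation above the Serrin threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For $2\le k<n/2$, we determine all isolated singularities of positive
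admissible solutions of $\sigma_k(-D^2w)=w^q$ when $q$ lies between the
Serrin exponent and the Hessian--Sobolev exponent of dimension $n-1$.
Neither symmetry nor a growth bound is assumed. At the critical exponent
of dimension $n$, a nonremovable singularity agrees with a single Fowler
solution up to a relative error $O(|x|)$. At every other exponent,
subcritical or supercritical, it is asymptotic to the explicit power
solution. We also prove radial symmetry in the punctured space, with no
condition at infinity up to the critical exponent. Explicit nonradial
solutions show that the classification fails at the upper endpoint. The
main tool is a momentum inequality for the envelope of a solution along
segments, which takes the place of the Kelvin transform.
\end{abstract}

\section{Introduction}

Above the Serrin exponent $n/(n-2)$, the isolated singularities of
$-\Delta w=w^q$ are described by three classical theorems. Gidas and
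Spruck~\cite{GS} proved that, for $q<(n+2)/(n-2)$, a nonremovable
singularity is asymptotic to the radial power solution. At
$q=(n+2)/(n-2)$, Caffarelli, Gidas and Spruck~\cite{CGS} proved
convergence to a Fowler solution. Bidaut-V\'eron and V\'eron~\cite{BVV}
obtained the power asymptotics for supercritical $q<(n+1)/(n-3)$, assuming
the bound $w=O(|x|^{-2/(q-1)})$.

We prove the counterparts of all three theorems for the fully nonlinear
equation
\begin{equation}\label{eq}
 \Q[w]:=\sigma_k(-D^2w)=w^q,\qquad 2\le k<n/2,
\end{equation}
and we do not assume a growth bound in the supercritical range. The
standard semilinear tools are unavailable here. There is no Kelvin
transform, no monotone energy on the cylinder is known, and interior second
derivative estimates for $\sigma_k$ fail in general when $k\ge3$.

\subsection{The operator and the three exponents}

Let $\Gamma_k$ be the cone of symmetric matrices with
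$\sigma_1,\dots,\sigma_k>0$. A $C^2$ function $w$ is \emph{admissible} if
$-D^2w\in\overline\Gamma_k$. A \emph{solution} is a positive admissible
function satisfying \eqref{eq}. The equation is elliptic at every solution,
so solutions are real analytic~\cite{Morrey}. The relevant exponents are
\[
 q_S=\frac{nk}{n-2k},\qquad q_*=\frac{(n+2)k}{n-2k},\qquad
 q_\sharp=\frac{(n+1)k}{n-1-2k},
\]
with $q_\sharp=\infty$ if $n=2k+1$. The first is the Serrin exponent. The
other two are Tso's critical exponents~\cite{Tso} in dimensions $n$ and
$n-1$. For $q>q_S$, put
\[
 \kappa=\frac{n-2k}k,\quad \alpha=\frac{2k}{q-k}<\kappa,\quad
 \gamma=(k+1)\alpha-(n-2k),\quad d_0=\frac1k\binom{n-1}{k-1},\quad
 \omega=|\Sph|.
\]
The equation is invariant under $w\mapsto r^\alpha w(x+r\,\cdot)$. The
number $\gamma$ has the sign of $q_*-q$, and $q<q_\sharp$ is equivalent to
$\gamma>-1$. For $0<s\le\kappa$ the function $|x|^{-s}$ is admissible, with
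\begin{equation}\label{power}
 \Q[|x|^{-s}]=kd_0s^k(\kappa-s)|x|^{-k(s+2)}.
\end{equation}
Thus $|x|^{-\kappa}$ is the fundamental solution, and \eqref{eq} has the
solution
\[
 A|x|^{-\alpha},\qquad A=\bigl(kd_0\alpha^k(\kappa-\alpha)\bigr)^{1/(q-k)}.
\]
For $q=q_*$, a \emph{Fowler solution} is a radial solution $W$ in
$\R^n\setminus\{0\}$ such that $r^\alpha W(r)$ is periodic, possibly
constant, in $\log r$.

We call a singularity \emph{removable} if $w$ is bounded near it. In that
case $w$ extends to a H\"older continuous solution in the sense of Hessian
measures; see \cite[Section~2.2]{MZ}.

\subsection{Background}

Building on the Hessian measures of Trudinger and Wang~\cite{TW} and the
potential estimates of Labutin~\cite{Labutin}, Ma and Zang~\cite{MZKH}
classified the isolated singularities of \eqref{eq} up to and including
$q=q_S$. In~\cite{MZ} they treated $p$-Laplace and Hessian systems on the
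Serrin curve. In that regime the leading blow-up limit is a fundamental
solution. For $q>q_S$ it solves the full equation, and its symmetry has to
be proved.

Radial solutions above $q_S$ were studied by S\'anchez and
Vergara~\cite{SV} and by Wang and Lei~\cite{WL}. Dai, Fu, Gui and
Qin~\cite[Theorems~1.1 and~1.6]{DFGQ} proved that \eqref{eq} has no solution
in $\R^n$ for $q_S<q<q_*$, and that all solutions in $\R^n$ are radial
bubbles for $q=q_*$. To our knowledge, nonradial isolated singularities have
not been classified for any $q>q_S$. The results of Li~\cite{Li} and Han,
Li and Teixeira~\cite{HLT} concern the $\sigma_k$-Yamabe equation and use
its conformal invariance.

The closest results are for the $p$-Laplacian. Yang~\cite{Yang} treated the
Sobolev exponent, and Xu and Yang~\cite{XY} the interval between the Serrin
and Sobolev exponents. Both obtain symmetry from Brock's continuous Steiner
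symmetrization~\cite{Brock}. That method rests on a P\'olya--Szeg\H o
inequality for first-order energies, and it has no known version for
admissible functions.

\subsection{Segment envelopes and radial symmetry}

Write $u=-w$ and $x=(x_1,x')$, and consider
\[
 v(x)=\sup_{|t|\le|x_1|}u(t,x').
\]
At each point, $v$ is touched from below by $u$ or by a reflection of $u$.
Hence it is $k$-convex and its defect $\sigma_k(D^2v)-(-v)^q$ is a
nonnegative measure. Moreover $v_1\ge0$ for $x_1>0$. By translation
invariance, the product of $v_1$ and the defect is a divergence, and its
flux through $\{x_1=0\}$ is the same as for $u$. This nonnegative product
is therefore controlled by the solution far from the singularity
(Proposition~\ref{envelope}).

At scale $r$ the natural size of its integral is $r^{-1-\gamma}$. For
$q<q_\sharp$ the defect must then vanish in every blow-up limit, which
forces the limit to be radial. The one-dimensional geometry is that of
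Alexandrov reflection and of Brock's flow. However, no starting position
for the plane and no energy comparison are needed. The conclusion is also
local in the limit, so it is available before any upper bound is known.

\subsection{Main results}

\begin{theorem}\label{main}
Let $q_S<q<q_\sharp$ and let $w$ be a solution in $B_1\setminus\{0\}$.
Then one and only one of the following occurs:
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item the singularity is removable;
\item $q\ne q_*$, and $|x|^\alpha w(x)\to A$ as $x\to0$;
\item $q=q_*$, and $w(x)=W(|x|)\bigl(1+O(|x|)\bigr)$ for a Fowler solution $W$.
\end{enumerate}
\end{theorem}

In case (ii), $r^\alpha w(r\,\cdot)\to A|\cdot|^{-\alpha}$ in
$C^\infty_\loc(\R^n\setminus\{0\})$. The next result is the global
counterpart.

\begin{theorem}\label{global}
Let $w$ be a solution in $\R^n\setminus\{0\}$. Assume either that
$q_S<q\le q_*$, or that $q_*<q<q_\sharp$ and $w=O(|x|^{-\alpha})$ at
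infinity. Then $w$ is radially symmetric about some point. That point is
the origin if the singularity is not removable.
\end{theorem}

The radial solutions are listed in Lemma~\ref{radial}. Both theorems fail
at the upper endpoint.

\begin{theorem}\label{endpoint}
Let $n\ge2k+2$ and $q=q_\sharp$. There is an explicit continuous family
$(w_\eps)_{\eps\in\R}$ of solutions in $\R^n\setminus\{0\}$, homogeneous of
degree $-\alpha$, such that $w_0=A|x|^{-\alpha}$ and $w_\eps$ is not radial
for $\eps\ne0$.
\end{theorem}

\begin{remark}
For $(n,k)=(6,2)$ the three exponents are $6$, $8$ and $14$. For $n=2k+1$,
Theorem~\ref{main} covers every $q>q_S$.
\end{remark}

\subsection{Proof strategy and organization}

Section~\ref{sec:local} contains local estimates and the radial analysis.
Section~\ref{sec:envelope} proves the envelope inequality and the symmetry
of blow-up limits. Section~\ref{sec:compact} obtains smooth compactness
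away from isolated concentration points. Section~\ref{sec:poles} analyzes
these points for $q=q_*$ through the Pohozaev identity, following the
scheme of Schoen and of Li and Zhu~\cite{LZ}. Section~\ref{sec:class}
excludes concentration and proves Theorem~\ref{main}.
Section~\ref{sec:global} proves Theorems~\ref{global} and~\ref{endpoint}.
The theorems of~\cite{DFGQ} are used only for Theorem~\ref{global}.

Until Section~\ref{sec:endpoint} we assume $q_S<q<q_\sharp$. Constants may
depend on $n,k,q$.

\section{Local estimates and radial solutions}\label{sec:local}

\subsection{Admissible matrices and regularity}

Let $T_{j-1}=D\sigma_j$ be the Newton tensors, with $T_{-1}=0$, and write
$T=T_{k-1}$. We use the following standard facts~\cite{Wang}. The cone
$\Gamma_k$ is convex. The function $\sigma_k^{1/k}$ is concave, monotone and
superadditive on $\overline\Gamma_k$. For $M,\widetilde M\in\overline\Gamma_k$
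one has $T(M):\widetilde M\ge0$, and $T_j>0$ on $\Gamma_k$ for $0\le j<k$.
Also
\[
 T_{j-1}:M=j\sigma_j,\qquad \tr T_j=(n-j)\sigma_j,\qquad
 T_j=\sigma_jI-T_{j-1}M,\qquad \dv T_j(D^2\phi)=0.
\]
If $M'$ is obtained by deleting the first row and column of $M$, and
$m=(M_{1l})_{l\ge2}$, then
\begin{equation}\label{block}
 \sigma_j(M)=\sigma_j(M')+M_{11}\sigma_{j-1}(M')-T_{j-2}(M')(m,m).
\end{equation}
Finally, $M\in\Gamma_k$ implies $M'\in\Gamma_{k-1}$.

Besides the Evans--Krylov and Schauder estimates~\cite{GT}, we need four
results.
\begin{description}[itemsep=2pt]
\item[(CNS)] In a ball, the problem $\Q[h]=\theta$, with constant
$\theta>0$ and smooth boundary data, has an admissible solution that is
smooth up to the boundary~\cite{CNS}.
\item[(CW)] Let $u,\phi$ be smooth on the closure of a bounded domain, with
Hessians in $\overline\Gamma_k$. Let $u<\phi$ inside, $u=\phi$ on the
boundary, and $\sigma_k(D^2u)=f(u)\ge f_0>0$. Then $(\phi-u)^4|D^2u|\le C$,
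where $C$ depends only on $n,k,f_0$, $\|f\|_{C^{1,1}}$, the diameter, and
the $C^1$ norms of $u$ and $\phi$ (\cite{CW}; see also
\cite[Section~4]{Wang}).
\item[(TW)] A continuous $k$-convex function $v$, that is, a local uniform
limit of smooth functions with Hessians in $\overline\Gamma_k$, has a
Hessian measure $\mu_k[v]$. It equals $\sigma_k(D^2v)\,dx$ for $v\in C^2$
and is weakly continuous under locally uniform convergence~\cite{TW}.
\item[(S)] Let $F(M,t,y)$ be nondecreasing in $M$, with $F(0,0,y)=0$.
Suppose that $F$ is uniformly elliptic and bounded in $C^2$ for
$|M|,|t|\le\delta$. Then solutions of $F(D^2\varphi,\varphi,y)=0$ in a ball
with sufficiently small supremum norm satisfy an interior $C^{2,\beta}$
bound. The constants depend only on these data~\cite[Theorem~1.1]{Savin}.
\end{description}

\subsection{Gradient bounds and barriers}

The proof of the first estimate is a logarithmic version of the Bernstein
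argument in~\cite{CW}.

\begin{lemma}\label{harnack}
\textup{(a)} Let $h>0$ be admissible with $\Q[h]=\theta h^s$ in $B_r(x)$,
where $\theta>0$ and $s\in\{0,q\}$. If $r^{2k}\theta h^{s-k}\le\Lambda$
there, then $r|\nabla\log h(x)|\le C(\Lambda)$.

\textup{(b)} Every solution in $\overline B_r(x)$ satisfies
$\min_{\overline B_r(x)}w\le C_0r^{-\alpha}$.
\end{lemma}

\begin{proof}
After shrinking and scaling, both functions are smooth on $\overline B_1$.
Let $\eta=1-|y|^2$.

(a) Put $\ell=-\log h$ and $M=D^2\ell-\nabla\ell\otimes\nabla\ell\in\Gamma_k$.
Then $\sigma_k(M)=F:=\theta e^{(k-s)\ell}\le\Lambda$, and Maclaurin's
inequality gives $F\le C\tr T$ for $T=T(M)$. At a maximum point of
$\eta|\nabla\ell|$, rotate so that $\nabla\ell=ge_1$. We may assume that
$\eta g$ is large. There $\ell_{1j}=-g\eta_j/\eta$ and
\[
 0\ge g^{-1}T^{ij}\ell_{1ij}+g^{-2}\sum_{l\ge2}T(Me_l,Me_l)-C\eta^{-2}\tr T.
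\]
The differentiated equation gives
\[
 g^{-1}T^{ij}\ell_{1ij}=2T^{1j}\ell_{1j}+(k-s)F\ge-C(g/\eta)\tr T.
\]
Since $M_{1j}=-g^2\delta_{1j}+O(g/\eta)$, we have $M_{11}<0$. So
\eqref{block} gives $T^{11}=\sigma_{k-1}(M')\ge\sigma_{k-1}(M)=c\tr T$.
Hence
\[
 \sum_{l\ge2}T(e_l,Me_l)=kF-T^{1j}M_{1j}\ge cg^2\tr T.
\]
By Cauchy--Schwarz, $\sum_{l\ge2}T(Me_l,Me_l)\ge cg^4\tr T$. Thus
$g^2\le C(g/\eta+\eta^{-2})$, which bounds $\eta g$.

(b) Let $t$ be the minimum of $w/\eta^2$. At a minimum point,
$0>\Delta w\ge t\Delta\eta^2=4t((n+2)|y|^2-n)$. Hence $\eta\ge2/(n+2)$
there, and $w^{q/k}\le-C\Delta w\le Ct\le Cw$.
\end{proof}

\begin{lemma}\label{barriers}
\textup{(a)} Let $U$ be bounded and open, let $p\notin\partial U$, and let
$w$ be a solution in $\overline U\setminus\{p\}$. Let
$\phi=a+c|x-z|^{-\kappa}$ with $a,c\in\R$, where $z\notin\overline U$ or
$c=0$. If $w\ge\phi$ on $\partial U$, then $w\ge\phi$ in $U\setminus\{p\}$.

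\textup{(b)} If $w$ is a solution in $B_1\setminus\{0\}$ and
$|x|^\alpha w(x)\to0$ at $0$, the singularity is removable.
\end{lemma}

\begin{proof}
(a) Let $\tau>0$. At an interior minimum of $w+\tau|x-p|^{-\kappa}-\phi$ we
would have $-D^2\phi\in\Gamma_k$, although $\Q[\phi]=0$. Let $\tau\to0$.

(b) Fix $0<s<\min\{\alpha,k/q\}$ and take the two-power barrier
$\phi=|x|^{-s}+\tau|x|^{-\alpha}$ (cf.~\cite{XY}). By \eqref{power} and
superadditivity, $\Q[\phi]\ge c|x|^{-2k}\phi^k$ with $c$ independent of
$\tau>0$. Choose $r_0$ so that $\Q[w]<c|x|^{-2k}w^k$ in
$B_{r_0}\setminus\{0\}$. Then $w/\phi$ has no interior maximum there, and it
tends to zero at $0$. Letting $\tau\to0$ gives $w\le C|x|^{-s}$, so
$\Q[w]\le C|x|^{-k}$.

The function $-|x|$ is admissible, with $\Q[-|x|]=\binom{n-1}k|x|^{-k}$.
For a large fixed $C'$, the function $w+C'|x|-\tau|x|^{-\kappa}$ therefore
has no interior maximum. Letting $\tau\to0$ bounds $w$.
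\end{proof}

By (a), the minimum of a solution over $\partial B_r$ is nonincreasing in $r$.

\subsection{The radial phase plane}

Let $W(r)$ be a radial solution in $\R^n\setminus\{0\}$. Admissibility gives
$W'<0$, so Lemma~\ref{harnack} yields
\begin{equation}\label{radial-bound}
 W\le C_1r^{-\alpha},\qquad |W'|\le Cr^{-\alpha-1},\qquad C_1=4^\alpha C_0.
\end{equation}
The equation reads $d_0(r^{n-k}(-W')^k)'=r^{n-1}W^q$. With $t=\log r$,
$X=r^\alpha W$ and $Y=(-r^{\alpha+1}W')^k$, it becomes
\begin{equation}\label{ode}
 \dot X=\alpha X-Y^{1/k},\qquad \dot Y=(\gamma-\alpha)Y+d_0^{-1}X^q.
\end{equation}
Define
\[
 E=\frac k{k+1}Y^{(k+1)/k}-\alpha XY+\frac{X^{q+1}}{d_0(q+1)}
   +\frac{\gamma\alpha^k}{k+1}X^{k+1}.
\]
The following facts are standard (cf.~\cite{SV,WL}).

\begin{lemma}\label{radial}
If $q\ne q_*$ and $X\not\equiv A$, then $(X(-\infty),X(+\infty))$ equals
$(A,0)$ for $q<q_*$ and $(0,A)$ for $q>q_*$. If $q=q_*$, then $E$ is
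constant. In that case either $E<0$ and $W$ is a Fowler solution, or $E=0$
and $X(\pm\infty)=0$.
\end{lemma}

\begin{proof}
The function $E$ is strictly convex in $Y$. Its minimum in $Y$ is attained
at $Y=(\alpha X)^k$ and equals
\[
 V(X)=\frac1{d_0}\Bigl(\frac{X^{q+1}}{q+1}-A^{q-k}\frac{X^{k+1}}{k+1}\Bigr).
\]
The equilibria in the closed quadrant are $(0,0)$ and $(A,(\alpha A)^k)$,
with energies $0$ and $V(A)=\min V<0$. The orbit is bounded, and
\[
 \dot E=\gamma\,(Y^{1/k}-\alpha X)\bigl(Y-(\alpha X)^k\bigr).
\]
If $\gamma\ne0$, then $E$ is monotone and is constant only on equilibria.
A nonconstant orbit therefore joins the two equilibria, in the order given
by the sign of $\gamma$.

Let $\gamma=0$. The levels $V(A)<E<0$ are closed curves in the open
quadrant and contain no equilibrium. If $E\ge0$, then at a zero of $\dot X$
we have $X>A$, hence $\dot Y>0$ and $\ddot X<0$. Thus $X$ is monotone near
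both ends and the orbit tends to equilibria. This forces $E=0$ and
$X(\pm\infty)=0$.
\end{proof}

\section{The envelope inequality and radial limits}\label{sec:envelope}

We first bound the defect of the envelope by the size of the solution on an
outer annulus. Nothing is assumed about the solution near its singular
point.

\subsection{The momentum of the envelope}

\begin{proposition}\label{envelope}
Let $p\in B_{R/2}$ with $p_1\ne0$, and let $w=-u$ be a solution in
$B_{4R}\setminus\{p\}$ with $w+R|\nabla w|\le N$ on $B_{4R}\setminus B_R$. Put
\[
 v(x)=\sup\{u(t,x'):|t|\le|x_1|,\ (t,x')\ne p\}.
\]
Let $G\subset B_{2R}\setminus\{x_1=0\}$ be an open set on which $v$ is
continuous and $|v_1|\ge\vartheta>0$ a.e. Then $v$ is $k$-convex in $G$, the
measure $\mathfrak d=\mu_k[v]-(-v)^qdx$ is nonnegative there, and
\begin{equation}\label{defect}
 \vartheta\,\mathfrak d(G)\le C\bigl(R^{n-1-2k}N^{k+1}+R^{n-1}N^{q+1}\bigr).
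\end{equation}
\end{proposition}

Replacing $w$ by $r^\alpha w(r\,\cdot)$ multiplies both sides of
\eqref{defect} by $r^{1+\gamma}$.

\begin{proof}
We may assume $R=1$ and $p_1<0$.

\smallskip
\noindent\emph{Step 1: the envelope is a subsolution.}
The function $v$ is even in $x_1$ and nondecreasing in $|x_1|$. It is
bounded, since $u(|x_1|,x')\le v\le0$. It is locally Lipschitz off the line
$\Lambda=\{x'=p'\}$, and $|v|,|v_1|\le N$ in $B_4\setminus\overline B_1$.

Let $x\notin\Lambda$ with $x_1\ge0$, and let the supremum be attained at
$(t,x')$. If $t=x_1$, then $u$ touches $v$ from below at $x$. If $t<x_1$,
then $|t+x_1-y_1|\le y_1$ for $y$ near $x$, so the reflection
$y\mapsto u(t+x_1-y_1,y')$ touches $v$ from below at $x$.

Let $\mathsf a=D\sigma_k^{1/k}(M)$ with $M\in\Gamma_k$. By concavity, $u$ and
its reflections satisfy $\mathsf a:D^2u\ge(-u)^{q/k}$. Hence
$\mathsf a:D^2v\ge(-v)^{q/k}$ off $\Lambda$ in the viscosity sense, and so
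in distributions. The inequality extends across $\Lambda$, because $v$ is
bounded and $\Lambda$ has codimension greater than two.

Let a superscript $\delta$ denote mollification at scale $\delta$, and put
$g_\delta=((-v)^{q/k})^\delta$. For $g>0$, the convex set
$\{M\in\Gamma_k:\sigma_k^{1/k}(M)\ge g\}$ is the intersection of the
half-spaces $\{\mathsf a:M\ge g\}$. Consequently
\begin{equation}\label{mollified}
 D^2v^\delta\in\Gamma_k,\qquad \sigma_k(D^2v^\delta)\ge g_\delta^k .
\end{equation}
By (TW), $v$ is $k$-convex in $G$ and $\mathfrak d\ge0$.

\smallskip
\noindent\emph{Step 2: the momentum identity.}
Fix a radial cutoff $0\le\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. Let
$\phi<0$ be smooth on $\overline B_3\cap\{x_1\ge s\}$, and put
$\psi=\chi\phi$. We evaluate $\sigma_k$ and $T$ at $D^2\phi$, and
$\sigma_j'$, $T_j'$ at the Hessian $D'^2\phi$ in $x'$. Multiply
$\partial_1\sigma_k=\dv(T\nabla\phi_1)$ by $\psi$ and integrate both sides
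by parts. This gives
\[
 \int_{x_1>s}\bigl(\phi_1\,T:D^2\psi+\psi_1\sigma_k\bigr)
 =-\int_{x_1=s}\bigl(\psi(\sigma_k-T^{1j}\phi_{1j})+\phi_1T^{1j}\psi_j\bigr).
\]
By \eqref{block}, we have $T^{11}=\sigma'_{k-1}$,
$(T^{1l})_{l\ge2}=-T'_{k-2}\nabla'\phi_1$ and
$\sigma_k-T^{1j}\phi_{1j}=\sigma_k'$. Therefore
\begin{equation}\label{momentum}
 (k+1)\int_{x_1>s}\chi\phi_1\sigma_k=-\mathcal R(\phi,s)-\mathcal S(\phi,s),
\end{equation}
where
\begin{align*}
 \mathcal R&=\int_{x_1>s}\bigl(2\phi_1T(\nabla\phi,\nabla\chi)
      +\phi\phi_1\,T:D^2\chi+\chi_1\phi\,\sigma_k\bigr),\\
 \mathcal S&=\int_{x_1=s}\bigl(\psi\sigma_k'+\phi_1\psi_1\sigma'_{k-1}
      +\tfrac12\phi_1^2\,T'_{k-2}:D'^2\psi\bigr).
\end{align*}
For the source term,
\begin{equation}\label{source}
 (q+1)\int_{x_1>s}\chi\phi_1(-\phi)^q
 =\int_{x_1=s}\chi(-\phi)^{q+1}+\int_{x_1>s}\chi_1(-\phi)^{q+1}.
\end{equation}
We use these identities for $(\phi,s)=(u,0)$ and $(v^\delta,2\delta)$.

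In both cases $D^2\phi\in\Gamma_k$ and $|\phi|,|\phi_1|\le N$ in a fixed
neighborhood of $\overline B_3\setminus B_2$. For cutoffs $\zeta$ supported
there, $j\int\zeta\sigma_j=\int\phi\,T_{j-1}:D^2\zeta$. By induction, the
local integrals of $\sigma_j$ are $O(N^j)$ for $j\le k$. Since
$T(\nabla\phi,\nabla\phi)=\frac12T:D^2\phi^2-k\phi\sigma_k$, its local
integrals are $O(N^{k+1})$. Cauchy--Schwarz now gives
$|\mathcal R|\le CN^{k+1}$. The last term of \eqref{source} is
$O(N^{q+1})$.

\smallskip
\noindent\emph{Step 3: the two fluxes through the plane agree.}
We claim that $\mathcal S(v^\delta,2\delta)\to\mathcal S(u,0)$. We have
\[
 k\sigma_k'=\dv'(T'_{k-1}\nabla'\phi),\qquad
 T'_{k-1}\nabla'\phi=\sigma'_{k-1}\nabla'\phi-\tfrac12T'_{k-2}\nabla'|\nabla'\phi|^2.
\]
Hence, on the slice,
\[
 k\int\psi\sigma_k'=-\int\sigma'_{k-1}\nabla'\phi\cdot\nabla'\psi
 -\frac12\int|\nabla'\phi|^2\,T'_{k-2}:D'^2\psi .
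\]
Also $T'_{k-2}:D'^2\phi=(k-1)\sigma'_{k-1}$. Thus
\[
 \mathcal S=\int_{x_1=s}\bigl(b\,\sigma'_{k-1}+B:T'_{k-2}\bigr),
\]
where $b$ and $B$ have compact support and are polynomials in $\phi$,
$\nabla'\phi$, $\phi_1^2$, $\chi_1\phi_1$, $\chi$, $\nabla'\chi$ and
$D'^2\chi$.

The function $u$ is smooth near the plane. For $0<x_1<3\delta$ we have,
almost everywhere,
\[
 v=u(0,x')+O(\delta),\qquad \nabla'v=\nabla'u(0,x')+O(\delta),\qquad
 v_1=|u_1(0,x')|+O(\delta).
\]
The first two hold because $v-u(0,\cdot)$ is a supremum of functions of
$x'$ with $C^1$ norm $O(\delta)$. For the third, either $u$ is monotone on
the segment and the supremum is taken at an endpoint, or $u_1=O(\delta)$ on
the whole segment. Since $\chi_1=0$ on the plane, the coefficients $b,B$ of
$(v^\delta,2\delta)$ converge uniformly to those of $(u,0)$.

Finally,
\[
 j\sigma_j'=\dv'(T'_{j-1}\nabla'\phi),\qquad
 (T_j')^{lm}=\sigma'_j\delta^{lm}-\partial_i\bigl((T'_{j-1})^{li}\phi_m\bigr).
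\]
On our slices $\sigma_j'\ge0$ for $j\le k-1$ and $T'_j\ge0$ for $j\le k-2$.
Nonnegative distributions that converge do so weakly as measures. By
induction on $j$, $\sigma'_{k-1}$ and $T'_{k-2}$ converge weakly as
measures to those of $u(0,\cdot)$. The claim follows.

\smallskip
\noindent\emph{Step 4: conclusion.}
Subtract \eqref{momentum} and \eqref{source} for $u$ from the same
identities for $v^\delta$. Since $u$ solves the equation,
\[
 \limsup_{\delta\to0}\int_{x_1>2\delta}\chi v_1^\delta
 \bigl(\sigma_k(D^2v^\delta)-(-v^\delta)^q\bigr)\le C(N^{k+1}+N^{q+1}).
\]
Here $v_1^\delta\ge0$, and its integrals along lines parallel to $e_1$ are
uniformly bounded. The difference $g_\delta^k-(-v^\delta)^q$ is bounded and
tends to zero locally uniformly off $\Lambda$. So we may replace
$(-v^\delta)^q$ by $g_\delta^k$. The integrand is then nonnegative by
\eqref{mollified}. Restricting it to compact subsets of $G$ or of its
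mirror image, and using (TW), we obtain \eqref{defect}.
\end{proof}

\subsection{Symmetry of blow-up limits}

A \emph{blow-up sequence} is a sequence $w_j=r_j^\alpha w(x_j+r_j\,\cdot)$,
where $w$ is a fixed solution in $B_1\setminus\{0\}$, $x_j\to0$ and
$r_j\to0$.

\begin{proposition}\label{rigid}
Let $W$ be a solution in a connected open set $\Omega$. Assume one of the
following:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item $W$ is the limit in $C^2_\loc(\Omega)$ of a blow-up sequence;
\item $\Omega=\R^n\setminus\{0\}$ and $W=O(|y|^{-\alpha})$ at infinity.
\end{enumerate}
Then there is $y_0\in\R^n$ such that $(y-y_0)\wedge\nabla W=0$ in $\Omega$.
\end{proposition}

\begin{proof}
Put $U=-W$ and $U_j=-w_j$, with $w_j=W$ in case (b). Fix $\bar y$ with
$\nabla U(\bar y)\ne0$. Let $e\perp\nabla U(\bar y)$ be a unit vector with
$U_{ee}(\bar y)>0$. Such vectors form a nonempty open set of tangent
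directions, because $k\ge2$ makes the tangential trace of $D^2U$ positive.

Take a ball $B$ about $\bar y$ with $U_{ee}>0$ on $\overline B\subset\Omega$.
On the line $\bar y+\R e$, choose points $y_\pm$ on opposite sides of
$\bar y$, very close to it, with $U(y_+)=U(y_-)$. Let $\iota$ be the
reflection exchanging them. We show that $U=U\circ\iota$ near $y_+$.

\smallskip
\noindent\emph{The defect vanishes.}
Choose reflections $\iota_j\to\iota$ in planes normal to $e$ that miss the
singular point of $U_j$. Let $G$ be a small ball about $y_+$. By convexity
along $e$, the envelope of $U_j$ with respect to the $j$-th plane equals
$V_j=\max\{U_j,U_j\circ\iota_j\}$ on $G$ for large $j$. Moreover
$|\partial_eV_j|\ge\vartheta>0$ there.

In case (a), apply Proposition~\ref{envelope} to $w$ with $R=1/5$, centered
at the projection of $0$ onto the corresponding plane. These centers tend
to $0$, so $N$ stays bounded. After scaling, the defect of $V_j$ on $G$ is
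$O(r_j^{1+\gamma})$. In case (b), apply it to $W$ with $R=j$. Then
$N=O(j^{-\alpha})$ by Lemma~\ref{harnack}, and the defect is
$O(j^{-1-\gamma})$. Since $\gamma>-1$, (TW) gives in both cases
\begin{equation}\label{nokink}
 \mu_k[V]=(-V)^qdx\quad\text{in }G,\qquad V=\max\{U,U\circ\iota\}.
\end{equation}

\smallskip
\noindent\emph{Reflection symmetry.}
The difference $\zeta=U-U\circ\iota$ solves a linear uniformly elliptic
equation in $G$ and vanishes at $y_+$. Suppose it is not identically zero
near $y_+$. Apply Hopf's lemma in a maximal ball on which $\zeta\ne0$,
centered close to $y_+$. This gives a point of $G$ where $\zeta=0$ and
$\nabla\zeta\ne0$.

Approximate $V$ by $V_\eps=U\circ\iota+\varphi_\eps(\zeta)$, where
$\varphi_\eps$ is a mollification of $t_+$. Then
$D^2V_\eps=M_\eps+\varphi_\eps''(\zeta)\nabla\zeta\otimes\nabla\zeta$, with
$M_\eps$ a convex combination of $D^2U$ and $D^2(U\circ\iota)$. Hence
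\[
 \sigma_k(D^2V_\eps)=\sigma_k(M_\eps)+\varphi''_\eps(\zeta)T(M_\eps)(\nabla\zeta,\nabla\zeta)
 \ge c\,\varphi_\eps''(\zeta)|\nabla\zeta|^2 .
\]
By the coarea formula and (TW), $\mu_k[V]$ charges a piece of the
hypersurface $\{\zeta=0\}$. This contradicts \eqref{nokink}.

\smallskip
\noindent\emph{Radial symmetry.}
By analyticity, $U=U\circ\iota$ near the segment $[y_-,y_+]$. So $\iota$
fixes $\bar y$, the unique minimum point of $U$ on that segment, and $e$ is
an eigenvector of $D^2U(\bar y)$. This holds for an open set of tangent
directions. Thus the tangent plane lies in a single eigenspace, with
positive eigenvalue.

With $\nu=\nabla U/|\nabla U|$, we obtain
$\nabla\nu=\lambda(I-\nu\otimes\nu)$ on $\{\nabla U\ne0\}$, where
$\lambda>0$. The level sets are therefore umbilic and the integral curves
of $\nu$ are straight. In some open set, the level sets are thus pieces of
spheres with a common center $y_0$. Analyticity extends
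$(y-y_0)\wedge\nabla U=0$ to $\Omega$.
\end{proof}

\section{Compactness and concentration points}\label{sec:compact}

To apply Proposition~\ref{rigid} we need $C^2$ convergence. Although there
is no interior estimate in a fixed ball, solutions in large domains admit
the comparison functions required in (CW).

\subsection{Sparse sequences}

Fix $K>\max\{2,2C_1^{1/\alpha}\}$. Two points $y,y'$ form a \emph{distant
pair} for $w$ if
\[
 |y-y'|\min\{w(y),w(y')\}^{1/\alpha}\ge K.
\]
This condition is scale invariant. Let $D=\R^n$ and $d(y)=1$, or
$D=\R^n\setminus\{0\}$ and $d(y)=|y|$. A sequence of solutions $w_j$ in
$D\cap B_{R_j}$, $R_j\to\infty$, is \emph{sparse} in $D$ if there is
$\delta\in(0,1/4]$ with the following property: for each $y\in D$ and all
large $j$, the ball $\overline B_{\delta d(y)}(y)$ contains no distant pair
for $w_j$. For example, the bound $w_j\le2^\alpha$ implies sparseness in
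$\R^n$, and $w_j\le K^\alpha|y|^{-\alpha}$ implies sparseness in
$\R^n\setminus\{0\}$.

\begin{proposition}\label{compact}
Let $(w_j)$ be sparse in $D$. After passing to a subsequence, there is a
set $Z$, locally finite in $D$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=2pt]
\item For $z\in Z$ there are $z_j\to z$ such that
$\eps_j:=w_j(z_j)^{-1/\alpha}\to0$ and, in a fixed neighborhood of $z$,
\begin{equation}\label{isolated}
 w_j(y)\le\min\{w_j(z_j),K^\alpha|y-z_j|^{-\alpha}\}.
\end{equation}
\item In $\Omega=D\setminus Z$, $w_j\to W$ locally uniformly. Either
$W\equiv0$, or $W$ is a solution and the convergence holds in
$C^\infty_\loc(\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a locally finite cover of $D$ by balls $B_{\delta d(y)}(y)$, invariant
under $y\mapsto2y$ if $0\notin D$. On each closed ball, \eqref{isolated}
holds with $z_j$ a maximum point of $w_j$. After a diagonal extraction,
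these points converge and the maximum values converge in $[0,\infty]$. Let
$Z$ consist of the limit points for which the values diverge. If a ball of
the cover contains $z\in Z$, its maximum points tend to $z$. This proves
(a) and local boundedness in $\Omega$. Since $\Omega$ is connected,
Lemma~\ref{harnack}(a) gives a locally uniform limit with $W\equiv0$ or
$W>0$.

Assume $W>0$, fix $y^*\in\Omega$, and put $\eps=W(y^*)/4$. We construct an
open set $U\Subset D$ containing $y^*$, with $\partial U\cap Z=\emptyset$,
and smooth admissible functions $h_j>0$ bounded in $C^1(\overline U)$, such
that for large $j$
\begin{equation}\label{comparison}
 h_j(y^*)\le\eps,\qquad w_j<\eps+h_j\quad\text{on }\partial U.
\end{equation}

Let $D=\R^n\setminus\{0\}$. Each dyadic annulus is covered by a fixed number
of the balls. So it contains a centered sphere whose distance from their
limit points is comparable to its radius. These spheres miss $Z$, and
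$W\le C|y|^{-\alpha}$ on them. Take $h_j=\eps|y^*|^\kappa|y|^{-\kappa}$.
Since $0<\alpha<\kappa$, the annulus $U$ between a very small and a very
large such sphere satisfies \eqref{comparison}.

Let $D=\R^n$. Take $R>2|y^*|$ with $\partial B_R\cap Z=\emptyset$. By (CNS),
solve
\[
 \Q[h_j]=\theta_j\ \text{ in }B_R,\qquad h_j=w_j\ \text{ on }\partial B_R,\qquad
 0<\theta_j<\min_{\overline B_R}\min\{w_j^q,R^{-2k}w_j^k\}.
\]
Comparison gives $\min_{\overline B_R}w_j\le h_j\le w_j$.
Lemma~\ref{harnack} then yields $|\nabla\log h_j|\le C/(R-|y|)$ and
$h_j(y^*)\le CR^{-\alpha}$, with $C$ independent of $R$ and $j$. Fix $R$ so
that $CR^{-\alpha}\le\eps$. Being superharmonic, $h_j$ lies above the
harmonic extension of its boundary values. The $w_j$ are uniformly
Lipschitz near $\partial B_R$. So \eqref{comparison} holds for a slightly
smaller ball $U$, independent of $j$.

In both cases put
\[
 \phi_j=\eps+h_j+\tau\sum_{z\in Z\cap U}|y-z|^{-\kappa},
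\]
with $\tau>0$ so small that $\phi_j(y^*)\le3\eps$. This function is
admissible. By \eqref{isolated} and $\alpha<\kappa$, we also have
$w_j<\phi_j$ on fixed small spheres about the points of $Z\cap U$. Hence the
component of $\{w_j>\phi_j\}$ containing $y^*$ lies in a fixed compact
subset of $\Omega$. Applying (CW) to $-w_j$ and $-\phi_j$ bounds $D^2w_j$
near $y^*$. The equation is then uniformly elliptic there, and the
Evans--Krylov and Schauder estimates prove (b).
\end{proof}

From now on we pass to such a subsequence without comment. For a sparse
blow-up sequence with $W>0$, Proposition~\ref{rigid} shows that $W$ is a
radial solution about some $y_0$. Its profile is defined for all radii,
because $\R^n\setminus\Omega$ is countable. We write $W=W(|y-y_0|)$, and
Lemma~\ref{radial} applies to it.

For $z\in Z$ put
\begin{equation}\label{psij}
 \psi_j(r)=r^\alpha\min_{|y-z_j|=r}w_j.
\end{equation}
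By \eqref{isolated} and Lemma~\ref{harnack}(a), $\psi_j\ge c_1>0$ on
$[\eps_j,2\eps_j]$.

\subsection{Concentration at noncritical exponents}

\begin{lemma}\label{noncritical}
Let $(w_j)$ be a sparse blow-up sequence. If $q<q_*$, then $Z=\emptyset$. If
$q>q_*$ and $z\in Z$, then $W>0$ and $z=y_0$.
\end{lemma}

\begin{proof}
Let $z\in Z$. The functions $\eps_j^\alpha w_j(z_j+\eps_j\,\cdot)$ form a
blow-up sequence. They are at most $1$ on expanding balls and equal $1$ at
the origin. Their limit is a bounded radial solution. For $q<q_*$ this
contradicts Lemma~\ref{radial}.

Let $q>q_*$. If the assertion fails, then $W$ is bounded near $z$. Fix
$0<\lambda<\min\{c_1,A\}$ and a small $r_*$. Then $\psi_j<\lambda$ on each
compact subset of $(0,r_*]$ for large $j$. So the largest $s_j\le r_*$ with
$\psi_j(s_j)=\lambda$ tends to zero. The blow-up sequence
$s_j^\alpha w_j(z_j+s_j\,\cdot)$ is bounded by $K^\alpha|y|^{-\alpha}$. Its
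limit $\widetilde W$ is positive and radial about some point, and
$r^\alpha\min_{|y|=r}\widetilde W\le\lambda$ for $r\ge1$. But this quantity
tends to $A$ at infinity, by Lemma~\ref{radial}.
\end{proof}

\section{Poles and necks at the critical exponent}\label{sec:poles}

In this section $q=q_*$, so $\alpha=n/(q+1)$. Concentration may now be
invisible in the limit $W$. We detect it through a second normalization.

\subsection{The Pohozaev integral at a pole}

Let $\Q[h]=\theta h^q$ with $\theta\ge0$. Put $T=T(-D^2h)$ and
$\zeta=(y-z)\cdot\nabla h+\alpha h$, and define
\[
 \Poh_\theta(h;z,r)=\int_{\partial B_r(z)}
 \Bigl(T(\zeta\nabla h-h\nabla\zeta)\cdot\nu-\frac{q-k}{q+1}\,\theta r h^{q+1}\Bigr).
\]
For smooth $h$, scale invariance gives
$T:D^2\zeta=-q\theta h^{q-1}\zeta$. Hence
\[
 \dv\bigl(T(\zeta\nabla h-h\nabla\zeta)\bigr)=(q-k)\theta h^q\zeta
 =\frac{q-k}{q+1}\,\theta\dv\bigl(h^{q+1}(y-z)\bigr).
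\]
Thus $\Poh_\theta$ is independent of $r$, and it vanishes if $h$ is smooth
in the whole ball. The quantity $\Poh_1$ is scale invariant. Direct
calculation gives, for a radial solution $W$ and for $c>0$,
\begin{equation}\label{poh-values}
 \Poh_1(W;0,r)=(k+1)\omega d_0E,\qquad
 \Poh_0(a+c|y|^{-\kappa};0,r)=-C_2ac^k,
\end{equation}
where $C_2=\omega kd_0\kappa^{k+1}$.

Let $(w_j)$ be sparse with $W\equiv0$. Fix $y^*\in\Omega$ and put
$m_j=w_j(y^*)$ and $h_j=w_j/m_j$. Then $\Q[h_j]=m_j^{q-k}h_j^q$ with
$m_j\to0$. By Lemma~\ref{harnack}(a), a subsequence of $h_j$ converges
locally uniformly in $\Omega$ to a function $H>0$ with
\begin{equation}\label{H-gradient}
 |\nabla\log H|\le C/\operatorname{dist}(y,\partial\Omega).
\end{equation}
Expansions like the next one appear in \cite[Section~6]{DFGQ} and, for the
$p$-Laplacian, in \cite[Section~2]{Yang}. We prove the form that we need.

\begin{lemma}\label{pole}
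Let $z\in Z$, or let $z=0$ and $\Omega=\R^n\setminus\{0\}$. Put
$\Phi=|y-z|^{-\kappa}$. There are $a,c\ge0$ such that $H-c\Phi\to a$ at $z$.
Moreover:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item if $a=0$ or $\Omega=\R^n\setminus\{z\}$, then $H=a+c\Phi$ in $\Omega$;
\item if $c>0$, then $m_j^{-k-1}\Poh_1(w_j;z,r)\to-C_2ac^k$ for small $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Comparison principles.}
By Lemma~\ref{barriers}(a), lower bounds $H\ge a'+c'\Phi$ pass from the
boundary of a domain to its interior, provided the boundary lies in
$\Omega$. Upper bounds with $c'\ge0$ do so on domains compactly contained
in $\Omega$. Indeed, $h_j-c'\Phi+\tau|y|^2$ has no interior maximum for
fixed $\tau>0$ and large $j$, because $\Q[h_j]\to0$.

The matrix $T(-D^2\Phi)$ is positive definite: its radial and tangential
eigenvalues are positive, in the ratio $(n-1):(\kappa+1)$. The operator
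$\mathcal L=T(-D^2\Phi):D^2$ satisfies $\mathcal L\Phi=0$ and
$\mathcal Lh_j\le0$. So $H$, and all limits of its rescalings about $z$, are
weak supersolutions of $\mathcal L$ and obey the strong minimum principle.

\smallskip
\noindent\emph{The leading coefficient.}
An underline denotes the minimum over $\partial B_r(z)$. Compare $H$ with
$r^\kappa\underline H(r)(\Phi-R^{-\kappa})$ and let $R\to\infty$. This gives
$H\ge r^\kappa\underline H(r)\Phi$ outside $B_r(z)$. Hence
$r^\kappa\underline H(r)$ decreases to some $c\ge0$ as $r\downarrow0$, and
$g=H-c\Phi\ge0$ in $\Omega$.

By \eqref{H-gradient}, the functions $H_r=r^\kappa H(z+r\,\cdot)$ are
precompact. Each limit is touched from below by $c|y|^{-\kappa}$, so
$H_r\to c|y|^{-\kappa}$. Comparison with $C+(c+\tau)\Phi$, $\tau\to0$, shows
that $g$ is bounded near $z$. Comparison with
$\underline g(r)+(c-\tau)\Phi$ shows that $\underline g(r)$ increases to
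some $a\ge0$ as $r\downarrow0$.

Put $g_r=g(z+r\,\cdot)$. Any uniform limit of $g_r$ on
$\{1/2\le|y|\le2\}$ is a supersolution whose minimum on each sphere is $a$.
It therefore equals $a$. If $c=0$, the family $g_r$ is precompact by
\eqref{H-gradient}, and so $g\to a$.

\smallskip
\noindent\emph{Regularity when $c>0$.}
We use the elliptic extension of \cite[Section~7.2]{MZ}. For $s>0$, let
$\mathsf F(M,s)$ be the number $\lambda$ with $M-\lambda I\in\Gamma_k$ and
$\sigma_k(M-\lambda I)=s$. It is nondecreasing in $M$. The matrices
$M_0=-cD^2|y|^{-\kappa}$ satisfy $\sigma_j(M_0)>0$ for $j<k$ and $T(M_0)>0$.
By the implicit function theorem, $\mathsf F$ extends smoothly to a
neighborhood of $(M_0,0)$ and is uniformly elliptic there.

The function $h=r^\kappa h_j(z+r\,\cdot)$ solves $\Q[h]=\theta h^q$, where
$\theta\to0$ as $j\to\infty$ for fixed $r$. Let $\phi_\theta$ be the radial
solution of this equation with the Cauchy data of $c|y|^{-\kappa}$ at
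$|y|=1$. It tends smoothly to $c|y|^{-\kappa}$ on $\{1/4\le|y|\le4\}$. Apply
(S) to $\varphi=\phi_\theta-h$, with
\[
 F(M,t,y)=\mathsf F\bigl(M-D^2\phi_\theta(y),\ \theta(\phi_\theta(y)-t)^q\bigr).
\]
For small $r$ and $j\ge j(r)$, we get a uniform $C^{2,\beta}$ bound for $h$
on $\{1/3\le|y|\le3\}$.

Thus $h_j\to H$ in $C^2$ near $\partial B_r(z)$, and $\Q[H]=0$ there. The
$H_r$ are bounded in $C^{2,\beta}$ and converge in $C^2$. So
$g_r=r^{-\kappa}(H_r-c|y|^{-\kappa})$ solves a linear uniformly elliptic
equation with uniformly H\"older coefficients. By Schauder estimates,
$g_r\to a$ in $C^2$ on $\{1/2\le|y|\le2\}$.

The limit in (b) is $\Poh_0(H;z,r)$, which is therefore independent of
small $r$. By homogeneity and \eqref{poh-values},
\[
 \Poh_0(H;z,r)=r^{-\kappa}\Poh_0\bigl(c|y|^{-\kappa}+r^\kappa g_r;0,1\bigr)
 =-C_2ac^k+o(1)\qquad(r\to0).
\]

\smallskip
\noindent\emph{Proof of \textup{(a)}.}
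If $a=0$, then $g\ge0$ vanishes at interior points, so $g\equiv0$. If
$\Omega=\R^n\setminus\{z\}$, then $\underline H(r)$ decreases to some $a'$
as $r\to\infty$. By \eqref{H-gradient} and the strong minimum principle,
$H\to a'$ at infinity. Comparison with $a'\pm\tau+(c\pm\tau)\Phi$ gives
$H=a'+c\Phi$.
\end{proof}

\subsection{Necks and single poles}

\begin{lemma}\label{neck}
Let $w_j$ be solutions in $B_{R_j}\setminus\{0\}$, $R_j\to\infty$, tending
to zero locally uniformly in $\R^n\setminus\{0\}$. Suppose that
$r^\alpha\min_{|y|=r}w_j$ is no larger at $r=1$ than at $r=1/2$ and $r=2$.
Then, along a subsequence, $\Poh_1(w_j;0,1)$ is negative and tends to zero.
\end{lemma}

\begin{proof}
The sequence is sparse with $Z=\emptyset$, so $H=a+c|y|^{-\kappa}$. By
hypothesis, $ar^\alpha+cr^{\alpha-\kappa}$ is not strictly monotone. Hence
$a,c>0$, and Lemma~\ref{pole}(b) applies.
\end{proof}

\begin{lemma}\label{critical}
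Let $(w_j)$ be sparse and let $z\in Z$. Suppose that
\begin{equation}\label{weak}
 |y-z|^\alpha W(y)\to0\qquad(y\to z).
\end{equation}
Then $W\equiv0$, $Z=\{z\}$, and $H=c|y-z|^{-\kappa}$ with $c>0$.
Condition \eqref{weak} holds for every sparse blow-up sequence.
\end{lemma}

\begin{proof}
The $w_j$ are smooth near $z$, so $\Poh_1(w_j;z,r)=0$ for small $r$. For a
blow-up sequence, \eqref{weak} is clear unless $W>0$ and $z=y_0$. In that
case \eqref{poh-values} gives $E=0$, and Lemma~\ref{radial} gives
\eqref{weak}.

Suppose that $W>0$, or that $W\equiv0$ and $c=0$. Then
$r^\alpha\underline W(r)$, respectively $r^\alpha\underline H(r)$, is
positive and tends to zero with $r$. So there are arbitrarily small $s$ for
which it is smaller at $s/2$ than at $s$. With $\psi_j$ as in \eqref{psij},
a diagonal choice gives
\[
 s_j\to0,\qquad s_j/\eps_j\to\infty,\qquad \psi_j(s_j/2)<\psi_j(s_j)\to0.
\]
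Let $t_j$ minimize $\psi_j$ among the radii $2^{-i}s_j\ge\eps_j$, $i\ge0$.
It is not the largest of them. It is not the smallest either, since
$\psi_j\ge c_1$ there.

The functions $t_j^\alpha w_j(z_j+t_j\,\cdot)$ are bounded by
$K^\alpha|y|^{-\alpha}$, and their minima on the unit sphere tend to zero.
By Lemma~\ref{harnack}(a) they satisfy the hypotheses of Lemma~\ref{neck}.
But they are smooth at the origin, so their Pohozaev integrals vanish. This
is a contradiction.

Hence $W\equiv0$ and $c>0$. Lemma~\ref{pole} gives $a=0$ and $H=c\Phi$. The
same conclusion would hold at any other point of $Z$, so $Z=\{z\}$.
\end{proof}

\section{Classification of the singularity}\label{sec:class}

Let $w$ be a solution in $B_1\setminus\{0\}$. We show first that its
dilations are sparse. We then follow the normalized spherical minimum
\[
 \psi(r)=r^\alpha\min_{|x|=r}w,
\]
which also plays a central role in~\cite{Yang}.

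\subsection{Sparseness of the dilations}

\begin{lemma}\label{sparse}
For every $r_j\to0$, the sequence $r_j^\alpha w(r_j\,\cdot)$ is sparse in
$\R^n\setminus\{0\}$.
\end{lemma}

\begin{proof}
Otherwise there are distant pairs $(x_j,x_j')$ for $w$ with $x_j\to0$ and
$d_j=|x_j-x_j'|\le|x_j|/(8j)$. If some distant pair $(x,x')$ satisfies
$|x-x_j|\le jd_j$ and $|x-x'|\le d_j/2$, replace $(x_j,x_j')$ by it and
repeat. The first point moves in total by at most a quarter of its original
distance from $0$. The process stops because $w$ is locally bounded.

For the final pairs, $w_j=d_j^\alpha w(x_j+d_j\,\cdot)$ is a blow-up
sequence that is sparse in $\R^n$. It has distant pairs $(0,e_j)$, and we
may assume $e_j\to e\in\Sph$. By Lemmas~\ref{noncritical}
and~\ref{critical} and by \eqref{radial-bound}, there is a point $y_0$ with
\[
 Z\subset\{y_0\},\qquad W\le C_1|y-y_0|^{-\alpha}.
\]
One of the points $0,e$ has distance at least $1/2$ from $y_0$. At that
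point $K\le W^{1/\alpha}\le2C_1^{1/\alpha}$, contrary to the choice of $K$.
\end{proof}

Let $w_j=r_j^\alpha w(r_j\,\cdot)$ with $r_j\to0$. Spherical minima are
monotone in the radius, and they converge on every sphere missing $Z$.
Therefore, locally uniformly for $s>0$,
\begin{alignat}{2}
 \psi(r_js)&\to s^\alpha W(s+|y_0|)&&\qquad\text{if }W>0,\label{psi-limit}\\
 \psi(r_js)/m_j&\to c\,s^\alpha(s+|z|)^{-\kappa}&&\qquad\text{if }q=q_*\text{ and }Z=\{z\}.\label{psi-pole}
\end{alignat}

\subsection{The dichotomy}

\begin{proposition}\label{dichotomy}
If $\liminf_{r\to0}\psi=0$, the singularity is removable. Otherwise, every
sequence $r_j\to0$ has a subsequence along which
$r_j^\alpha w(r_j\,\cdot)$ converges in $C^\infty_\loc(\R^n\setminus\{0\})$.
The limit is $A|y|^{-\alpha}$ if $q\ne q_*$, and a Fowler solution if
$q=q_*$.
\end{proposition}

\begin{proof}
If $\liminf\psi>0$, then $W>0$ and the limit in \eqref{psi-limit} has a
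positive lower bound. So $y_0=0$. Lemmas~\ref{noncritical}
and~\ref{critical} give $Z=\emptyset$, and Lemma~\ref{radial} identifies
$W$. Now let $\liminf\psi=0$. By Lemma~\ref{barriers}(b), it suffices to
show that $|x|^\alpha w\to0$.

\smallskip
\noindent\emph{Noncritical exponents.}
Suppose that $0<\lambda<\min\{A,\limsup\psi\}$. There are intervals
$[r_j,r_j']$, with $r_j'\to0$, such that $\psi\le\lambda$ on them,
$\psi=\lambda$ at both ends, and the minimum of $\psi$ over them tends to
zero. By \eqref{psi-limit}, $r_j'/r_j\to\infty$.

If $q>q_*$, the limit at scale $r_j$ satisfies
$s^\alpha W(s+|y_0|)\le\lambda$ for $s\ge1$. This contradicts
Lemma~\ref{radial}. If $q<q_*$, the limit at scale $r_j'$ has $Z=\emptyset$
and is unbounded near its center, so $y_0=0$. Then
$s^\alpha W(s)\le\lambda$ for $s\le1$, which again contradicts
Lemma~\ref{radial}.

Hence $\psi\to0$. Every limit $W$ vanishes, and $Z=\emptyset$ by
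Lemma~\ref{noncritical}. So $|x|^\alpha w\to0$.

\smallskip
\noindent\emph{The critical exponent.}
We claim that no sequence $r_j\to0$ satisfies
\begin{equation}\label{local-min}
 \psi(r_j)\to0,\qquad \psi(r_j)\le\min\{\psi(r_j/2),\psi(2r_j)\}.
\end{equation}
For such a sequence $W\equiv0$. The limit in \eqref{psi-pole} is strictly
log-concave in $\log s$, so \eqref{local-min} forces $Z=\emptyset$. By
Lemma~\ref{neck}, $\Poh_1(w_j;0,1)$ is negative and tends to zero along a
subsequence. But it equals the constant $\Poh_1(w;0,1/2)$. This proves the
claim.

Thus the sequence $\psi(2^{-i})$ has lower limit zero and has no local
minima with small values. Once it reaches a small record low, it must keep
decreasing. So it eventually decreases to zero. Along any sequence of
dyadic radii we get $W\equiv0$. If $Z\ne\emptyset$, the limit in
\eqref{psi-pole} would be nondecreasing along $s=2^l$, $l\in\mathbb Z$,
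although it tends to zero at infinity. Hence $Z=\emptyset$, and
$|x|^\alpha w\to0$.
\end{proof}

\subsection{Convergence to one Fowler solution}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{dichotomy}, only the case of a nonremovable singularity
with $q=q_*$ remains. We use Jacobi fields, in the spirit of Korevaar,
Mazzeo, Pacard and Schoen~\cite{KMPS}. Write
$L_w=T(-D^2w):D^2+qw^{q-1}$.

\smallskip
\noindent\emph{Step 1: a convexity inequality.}
Let $W$ be a Fowler solution. Let $T_r,T_\theta>0$ be the radial and
tangential eigenvalues of $T(-D^2W)$. By periodicity,
$\rho:=r^{n-1}T_rW'^2\asymp r^{-1}$. Since $L_W\partial_iW=0$, a function
$\xi=W'\varphi$ satisfies
\[
 r^{n-1}W'L_W\xi=(\rho\varphi_r)_r+r^{n-3}T_\theta W'^2(\Delta_{\Sph}+n-1)\varphi .
\]
Suppose that $\xi$ has zero spherical means, and put
$\eta(r)=\|\varphi(r\,\cdot)\|_{L^2(\Sph)}$. The Poincar\'e and Kato
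inequalities give, in distributions,
\begin{equation}\label{kato}
 (\rho\eta')'\ge-r^{n-1}|W'|\,\|(L_W\xi)(r\,\cdot)\|_{L^2(\Sph)}.
\end{equation}

\smallskip
\noindent\emph{Step 2: angular decay.}
Let $\xi=x_l\partial_mw-x_m\partial_lw$. It solves $L_w\xi=0$ and has zero
spherical means. By Proposition~\ref{dichotomy},
$N(r)=r^\alpha\max_{|x|=r}|\xi|\to0$. We claim that $N(r)=O(r^{3/4})$.

Otherwise choose $s_j\to0$ at which $r^{-3/4}N(r)$ attains a positive
maximum over $[s_j,1/2]$. Let $r_j$ maximize $N$ on $(0,s_j]$. Then
\[
 N(r)\le N(r_j)\max\{1,(r/r_j)^{3/4}\}\qquad(0<r\le1/2).
\]
A subsequence of $r_j^\alpha\xi(r_j\,\cdot)/N(r_j)$ converges to a nonzero
solution of $L_W\xi_\infty=0$, for some Fowler solution $W$. The
corresponding $\eta$ satisfies $0\le\eta\le C\max\{r,r^{7/4}\}$. By
\eqref{kato}, it is convex in the variable $\int_0^r\rho^{-1}\asymp r^2$. In
that variable it vanishes at $0$ and is sublinear at infinity. So
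$\eta\equiv0$, a contradiction.

Let $\bar w$ be the spherical mean of $w$. Interior estimates for $\xi$ now
give
\begin{equation}\label{angular}
 |D^i(w-\bar w)|\le C|x|^{3/4-\alpha-i},\qquad i=0,1,2.
\end{equation}

\smallskip
\noindent\emph{Step 3: the phase.}
Expand $\Q[w]-w^q$ about $\bar w$ and average over spheres. The linear term
has mean zero. By \eqref{angular}, the variables $(X,Y)$ of $\bar w$ solve
\eqref{ode} with an error $O(e^{3t/2})$ in the second equation, as
$t\to-\infty$. They eventually stay in a compact subset of $\{E<0\}$.
Since $\dot E=O(|\nabla E|e^{3t/2})$, we have $E=E_0+O(e^{3t/2})$ for some
$E_0\in[V(A),0)$.

If $E_0=V(A)$, which is a nondegenerate minimum, then
$|\nabla E|\le C(E-E_0)^{1/2}$. Integration gives
$(E-E_0)^{1/2}=O(e^{3t/2})$. If $E_0>V(A)$, choose coordinates
$(E,\varphi)$ near the closed orbit in which the exact flow is
$\dot\varphi=\varpi(E)$, with $\varpi$ smooth. Then
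$\dot\varphi=\varpi(E_0)+O(e^{3t/2})$. In both cases $(X,Y)$ is within
$O(e^{3t/2})$ of a single exact trajectory. So there is a Fowler solution
$W$ with
\begin{equation}\label{mean}
 |D^i(\bar w-W)|\le C|x|^{3/2-\alpha-i},\qquad i=0,1,2.
\end{equation}

\smallskip
\noindent\emph{Step 4: the rate.}
By \eqref{angular} and \eqref{mean},
$L_W\xi=(L_W-L_w)\xi=O(r^{3/2-\alpha q})$. Since $\alpha(q+1)=n$,
\eqref{kato} gives $(\rho\eta')'\ge-Cr^{-1/2}$. Integrating from $r$ to a
fixed radius yields $\rho\eta'\le C$. As $\eta(0+)=0$, we get
$\eta\le Cr^2$. Interior estimates give $N(r)=O(r)$, so
$w=\bar w\,(1+O(|x|))$. Together with \eqref{mean}, this proves (iii).
\end{proof}

\section{Solutions in the punctured space}\label{sec:global}

\subsection{Decay at infinity}

\begin{proof}[Proof of Theorem~\ref{global}]
By Proposition~\ref{rigid}(b), it suffices to prove that
$w=O(|x|^{-\alpha})$ at infinity when $q\le q_*$. If the resulting center is
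not the origin, then $w$ is bounded near $0$.

Let $q<q_*$ and suppose that the bound fails. The doubling
lemma~\cite[Lemma~5.1]{PQS} gives rescalings of $w$ that equal $1$ at the
origin and are at most $2^\alpha$ on $B_j$. By Proposition~\ref{compact},
they converge to a solution in $\R^n$. This contradicts
\cite[Theorem~1.1]{DFGQ}.

Let $q=q_*$. We first note that every sparse sequence satisfies
\eqref{weak}. Indeed, if $W>0$ and $z\in Z$, then $\Poh_1(W;z,r)=0$. Fowler
solutions have a negative Pohozaev integral, so
Proposition~\ref{dichotomy} shows that $W$ is bounded near $z$. Thus
Lemma~\ref{critical} applies to all sparse sequences. In particular, a
positive limit of a sequence that is sparse in $\R^n$ is a solution in
$\R^n$. It is radial by \cite[Theorem~1.6]{DFGQ}.

The proof of Lemma~\ref{sparse} therefore applies with $|x_j|\to\infty$, and
$r_j^\alpha w(r_j\,\cdot)$ is sparse whenever $r_j\to\infty$. It remains to
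show that $Z=\emptyset$ for dyadic $r_j$. If
$\liminf_{i\to\infty}\psi(2^i)>0$, then $W>0$, and this follows from
Lemma~\ref{critical}. Otherwise \eqref{local-min} is excluded exactly as
before, so $\psi(2^i)$ eventually decreases. If $Z\ne\emptyset$, the limit
in \eqref{psi-pole} would be nonincreasing along $s=2^l$, $l\in\mathbb Z$,
although it tends to zero as $s\to0$.
\end{proof}

\subsection{Nonradial solutions at the endpoint}\label{sec:endpoint}

For the Laplacian, nonradial homogeneous solutions at $q=(n+1)/(n-3)$ come
from the conformal group of $\Sph$. Here we construct a level set directly,
through its support function.

\begin{proof}[Proof of Theorem~\ref{endpoint}]
At $q=q_\sharp$ we have $\alpha+1=(n-k)/(k+1)$. Put $\lambda_0=k/(k+1)$ and
$\lambda_1=(k-1)/(k+1)$. For $\tau\in[-1,1]$, define
$\lambda(\tau)>\lambda_0$ and $s(\tau)>0$ by
\[
 \frac{\lambda-1}{\sqrt{\lambda-\lambda_0}}=\eps\tau,\qquad
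 s^{2k}=\lambda^{k-1}(\lambda-\lambda_0).
\]
The first expression is an increasing diffeomorphism from
$(\lambda_0,\infty)$ onto $\R$, so both functions are smooth.
Differentiation gives successively
\[
 \tau\lambda'=\frac{2(\lambda-1)(\lambda-\lambda_0)}{\lambda-\lambda_1},\qquad
 s-\tau s'=\frac s\lambda,\qquad
 s''=\frac{s'^2}{s(\lambda-\lambda_1)}.
\]
Put $b=(1-\tau^2)s'^2/s^2$. Regard $s$ as a function of $\nu\in\Sph$ through
$\tau=\nu_n$. The matrix $\nabla^2s+sI$ has the eigenvalue $s/\lambda$ with
multiplicity $n-2$. In the meridian direction $e$ it has the eigenvalue
$s/\xi$, where
\begin{equation}\label{meridian}
 \frac1\xi=\frac1\lambda+\frac b{\lambda-\lambda_1}.
\end{equation}
All eigenvalues are positive. So $s$ is the support function of a smooth
strictly convex body containing $0$, and they are its principal radii. The
body is a centered ball only when $\eps=0$.

Let $\varrho$ be the function homogeneous of degree one that equals $1$ on
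the boundary. Consider the boundary point $x=s\nu+\nabla s$, and orient $e$
so that $\nabla s=s\sqrt b\,e$. There $\nabla\varrho=\nu/s$ and
$D^2\varrho\,x=0$. On the tangent plane, $sD^2\varrho$ is the second
fundamental form. Hence
\[
 M:=-\frac{s^2}\alpha D^2\varrho^{-\alpha}=s^2D^2\varrho-(\alpha+1)\nu\otimes\nu
\]
equals $\lambda I$ on the orthogonal complement of $e$ and $\nu$. On their
span it equals
\[
 \xi\,(e-\sqrt b\,\nu)\otimes(e-\sqrt b\,\nu)-(\alpha+1)\nu\otimes\nu,
\]
which has trace $(1+b)\xi-\alpha-1$ and determinant $-(\alpha+1)\xi$. Thus
\[
 \sigma_k(M)=\binom{n-2}{k-1}\lambda^{k-1}
 \Bigl[\frac{n-k-1}k\lambda-(\alpha+1)+\xi\Bigl(1+b-\frac{\lambda_1}\lambda\Bigr)\Bigr].
\]
By \eqref{meridian}, the last term in the bracket is $\lambda-\lambda_1$.
The bracket is therefore $\frac{n-1}k(\lambda-\lambda_0)$, and
$\sigma_k(M)=\binom{n-1}ks^{2k}$. By homogeneity,
\[
 w_\eps=\Bigl(\alpha^k\binom{n-1}k\Bigr)^{1/(q-k)}\varrho^{-\alpha}
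\]
satisfies \eqref{eq} in $\R^n\setminus\{0\}$, and $w_0=A|x|^{-\alpha}$. The
cone $\Gamma_k$ is a connected component of $\{\sigma_k>0\}$, so continuity
in $\eps$ shows that every $w_\eps$ is admissible.
\end{proof}

\end{document}
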